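\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pro}{\mathbb P}
\newcommand{\cJ}{\mathcal J}
\newcommand{\eps}{\varepsilon}
\newcommand{\dint}{\mathrm d}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[]{The possible rate functions\\ of random projections of convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Convex bodies, large deviations, log-concave measures, moderate deviations, random projections, Stiefel manifold, stochastic localization}
\subjclass[2020]{Primary: 60F10. Secondary: 52A23, 60B20, 60H30}

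\begin{abstract}
Let $X_n$ be isotropic log-concave random vectors in $\R^n$, and let $I$ be uniformly distributed on the Stiefel manifold of orthonormal $d$-frames. At every scale $1\ll s_n\ll\sqrt n$ we determine all rate functions that can govern the large deviations, at speed $s_n^2$, of the law of $I^*X_n/s_n$ given $I$. If $s_n^{-1}\sqrt{n/(2\log n)}\to\rho$, they are precisely the functions $J(|x|)$ with $J(0)=J'(0)=0$, $0\le J''\le1$ and $J(r)=r^2/2$ for $r\le\rho$. Every sequence has a subsequence with such a rate function, and each of these functions is attained by convex bodies. The cube and the regular simplex are the two extreme cases, and universality ends exactly at distance $\sqrt{n/(2\log n)}$ from the origin. The main tool is a sharp estimate for Eldan's stochastic localization: the covariance process stays bounded until time $(1-\eps)/(2\log n)$.
\end{abstract}

\maketitle

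\section{Introduction \& Main Results}

\subsection{General introduction}

A probability measure on $\R^n$ is isotropic if it is centered and has identity covariance. We call a convex body isotropic if its uniform distribution is. By Klartag's central limit theorem \cite{K07}, a typical low-dimensional marginal of an isotropic log-concave measure is nearly Gaussian. The approximation holds pointwise up to distance $n^c$ from the origin \cite{EK}, see also \cite{So}, and its optimal rate in the Kolmogorov distance is known \cite{K26}. The central part of a typical marginal therefore says nothing about the body it comes from.

The tails do say something. Gantert, Kim and Ramanan \cite{GKR} proved large deviations principles (LDPs) for random projections of $\ell_p^n$-balls, with rate functions that depend on $p$. Kabluchko, Prochno and Th\"ale \cite{KPT} treated $d$-dimensional projections of the cube and of product measures. Their result is quenched: the projection is drawn once and then kept fixed. Further quenched LDPs appear in \cite{KR,LRX}. These works concern distances of order $\sqrt n$ and measures close enough to products for the rate function to be computed. Annealed results, in which one averages over the projection, are available more generally \cite{APT,KLR}, but they only see the law of the Euclidean norm. For the tails of a fixed marginal of an arbitrary convex body, the literature offers inequalities with unspecified constants in the exponent. These are super-Gaussian lower bounds \cite{Pa,K17}, and sub-Gaussian upper bounds in typical \cite{Mi} or well-chosen \cite{LM} directions.

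If large deviations are to tell convex bodies apart, as proposed in \cite{GKR,KPT}, two questions arise. How far from the origin must one go before typical marginals of two bodies can decay at different exponential rates? And which rate functions are possible from that point on? We answer both, for all convex bodies and at all scales below $\sqrt n$.

\subsection{Main results}

Throughout, $\mu_n$ is an isotropic log-concave probability measure on $\R^n$, and the \emph{scale} $(s_n)$ is a positive sequence with
\[
s_n\to\infty,\qquad \frac{s_n}{\sqrt n}\to0,\qquad \frac{b_n}{s_n}\to\rho\in[0,\infty],\qquad\text{where}\quad b_n:=\sqrt{\frac{n}{2\log n}}.
\]
The dimension $d=d_n$ of the projection satisfies $d=o(\min\{s_n^2,n/s_n^2\})$; in particular, it may be fixed. Let $I:\R^d\to\R^n$ be uniformly distributed on the Stiefel manifold, and let $f_n$ be the upper semi-continuous density of the random measure $\mu_n\circ(I^*)^{-1}$ on $\R^d$. We say that $(\mu_n)$ has \emph{profile} $J:[0,\infty)\to[0,\infty)$ if, for every $R>0$,
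\[
\sup_{|x|\le R}\big|s_n^{-2}\log f_n(s_nx)+J(|x|)\big|\longrightarrow0\qquad\text{in probability}.
\]
Let $\cJ_\rho$ be the class of differentiable functions $J:[0,\infty)\to[0,\infty)$ such that $J(0)=J'(0)=0$,
\[
0\le J'(r')-J'(r)\le r'-r\quad\text{for } r\le r',\qquad\text{and}\qquad J(r)=r^2/2\quad\text{for } r\le\rho.
\]

\begin{thm}\label{thm:main}
\begin{enumerate}
\item[(a)] Every subsequence of $(\mu_n)$ has a further subsequence which has a profile, and this profile belongs to $\cJ_\rho$.
\item[(b)] For every $J\in\cJ_\rho$ there are isotropic convex bodies $K_n\subset\R^n$ whose uniform distributions have profile $J$.
\end{enumerate}
\end{thm}

In the language of \cite{KPT} this reads as follows.

\begin{cor}\label{cor:ldp}
Let $d$ be fixed and put $\mu_n^I:=\mu_n\circ(s_n^{-1}I^*)^{-1}$. If $(\mu_n)$ has profile $J$, then every subsequence has a further subsequence along which $(\mu^I_n)$ satisfies an almost sure LDP with speed $s_n^2$ and rate function $J(|\cdot|)$. Conversely, the rate function of any almost sure LDP for $(\mu_n^I)$ with speed $s_n^2$ equals $J(|\cdot|)$ for some $J\in\cJ_\rho$.
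\end{cor}

The class $\cJ_\infty$ contains only the Gaussian profile, so the substance of Theorem \ref{thm:main} lies in the case $\rho<\infty$. The largest element of $\cJ_\rho$ is then $r^2/2$, which is the profile of the cube. The smallest is
\[
H_\rho(r):=\begin{cases}r^2/2,&r\le\rho,\\ \rho r-\rho^2/2,&r>\rho,\end{cases}
\]
which is the profile of the regular simplex. Thus typical marginals of all convex bodies have the same exponential decay up to distance $b_n$, but not up to $(1+\eps)b_n$. Beyond $b_n$ a single constraint survives: a convex profile can occur if and only if it is nowhere more curved than the Gaussian one. At the scale $\sqrt n$ even this constraint fails, since the rate function of the cube is infinite outside a ball \cite{KPT}. We do not classify the rate functions at that scale.

The location of the threshold comes from our second result. Let $X$ be a random vector and $(B_t)$ an independent standard Brownian motion in $\R^n$. The \emph{covariance process} of Eldan's stochastic localization \cite{El,LV} is $A_t:=\mathrm{Cov}(X\mid tX+B_t)$.

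\begin{thm}\label{thm:cov}
For every $\eps\in(0,1/2)$ there are $M,n_0<\infty$ such that, for all $n\ge n_0$ and all compactly supported isotropic log-concave random vectors $X$ in $\R^n$,
\[
\Pro\Big(\|A_t\|\le M\ \text{ for all }\ t\le\frac{1-\eps}{2\log n}\Big)\ge1-2n^{-\eps/2}.
\]
For the regular simplex this fails if $1-\eps$ is replaced by $1+\eps$ in the range of $t$.
\end{thm}

Boundedness up to time $c/\log n$ follows from Eldan's argument and the third-moment bound of Letwin \cite{Le} and Bizeul \cite{Bi}. That this order cannot be improved was also known \cite{KL}. The usual argument bounds the It\^o term of a trace $\Tr F(A_t)$ pointwise, which loses a constant factor. We integrate this term by parts instead. Because the third cumulant $T$ is symmetric in all three indices, the leading term is then controlled by the norm of $\sum_kT_k\otimes T_k$. A sharp bound on this norm follows from the moment-map inequality of \cite{CK,Le,Bi}.

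Several ideas are taken from earlier work. Comparing gauges with Gaussian averages by stochastic localization goes back to Eldan and Lehec \cite{EL}, and it gave the optimal mean width bounds of \cite{Bi,PP}. Sorting the entries of $T$ by spectral level is in the spirit of Guan \cite{Gu}. The integration by parts is modeled on the Fock space approach to non-commutative Khintchine inequalities \cite{Bu}. The passage from Gaussian to uniform projections follows \cite{KPT}.

\medskip
Section \ref{sec:special} treats the cube and the simplex, and constructs the bodies for Theorem \ref{thm:main}(b). Section \ref{sec:prelim} collects the tools. Gaussian projections are analyzed in Section \ref{sec:gauss}, and Section \ref{sec:uniform} transfers the result to uniform ones. Theorem \ref{thm:cov} is proved in Section \ref{sec:cov}.

\section{Some special cases}\label{sec:special}

From now on we write $s=s_n$ and $b=b_n$. Let $\Lambda_n(\theta):=\log\int e^{\langle\theta,x\rangle}\mu_n(\dint x)$, let $G$ be a standard Gaussian vector in $\R^n$, and put
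\[
L_n(\lambda):=s^{-2}\Lambda_n\big(\lambda sG/\sqrt n\big),\qquad\lambda\ge0.
\]
Let $\ell:[0,\infty)\to[0,\infty]$ be non-decreasing with $\ell(0)=0$. We write $L_n\to\ell$ if $L_n(\lambda)\to\ell(\lambda)$ in probability at every $\lambda>0$ at which $\ell$ is continuous as a map into $[0,\infty]$. We also put $\ell^*(r):=\sup_{\lambda\ge0}(\lambda r-\ell(\lambda))$. The following criterion is proved in Section \ref{sec:uniform}.

\begin{proposition}\label{prop:criterion}
If $L_n\to\ell$ and $\ell(\lambda)\ge\lambda^2/2$ for all $\lambda$, then $(\mu_n)$ has profile $\ell^*$.
\end{proposition}

Let $\Psi_\rho$ be the class of convex, lower semi-continuous functions $\psi:[0,\infty)\to[0,\infty]$ with $\psi(\lambda)=0$ for $\lambda\le\rho$. The Legendre-Fenchel transform exchanges $1$-strong convexity and $1$-Lipschitz continuity of the derivative \cite[Proposition 12.60]{RW}. Applying this to even extensions, we get
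\begin{equation}\label{eq:dual}
\cJ_\rho=\big\{(\lambda^2/2+\psi)^*:\psi\in\Psi_\rho\big\}.
\end{equation}

\subsection{The cube}

If $U$ is uniform on $[-\sqrt3,\sqrt3]^k$, then
\begin{equation}\label{eq:cube}
\frac{|v|^2}2-C\sum_{i}v_i^4\le\log\E e^{\langle v,U\rangle}\le\frac{|v|^2}{2},\qquad v\in\R^k.
\end{equation}
Since $s^2=o(n)$, the isotropic cube has $L_n\to\lambda^2/2$. Its profile is therefore $r^2/2$ at every scale. This settles Theorem \ref{thm:main}(b) for $\rho=\infty$.

\subsection{The regular simplex}\label{sec:simplex}

The $n+1$ vertices $v$ of the isotropic regular simplex $\Delta$ have length $\sqrt{n(n+2)}$ and equal pairwise inner products. Hence $\max_v\langle v,G\rangle=(1+o(1))n\sqrt{2\log n}$ in probability. The inclusion $\delta v+(1-\delta)\Delta\subseteq\Delta$ and Jensen's inequality give
\[
\Lambda_n(\theta)\ge\delta\max_v\langle v,\theta\rangle+n\log(1-\delta),\qquad 0<\delta<1.
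\]
At $\theta=\lambda sG/\sqrt n$ the maximum is $(1+o(1))n\lambda s/b$. If $\lambda>\rho$, a small $\delta$ makes the right-hand side at least a constant multiple of $n$, so $L_n(\lambda)\to\infty$. By Proposition \ref{prop:gauss} below, $L_n(\lambda)\to\lambda^2/2$ for $\lambda<\rho$. The profile is thus $H_\rho$.

\subsection{Bodies with a prescribed profile: Proof of Theorem \ref{thm:main}(b)}

Let $\rho<\infty$ and $\psi\in\Psi_\rho$. Put $m:=\lfloor n/\log^3n\rfloor$ and $k:=n-m$. Then $m\log n=o(sb)$ and $sb=O(s^2)$. The function $w(\tau):=\psi^*(\tau)-\rho\tau$, $\tau\ge0$, is convex, lower semi-continuous and non-negative, with $w(0)=0$. In particular it is non-decreasing. For $x\in[0,\infty)^m$ write $r:=x_1+\dots+x_m$, and define
\[
V(x):=r+s^2w\Big(\frac{(r-2m)_+}{sb}\Big),\qquad
K:=\Big\{(x,z)\in[0,\infty)^m\times\R^k:\|z\|_\infty\le\sqrt3\Big(1-\frac{V(x)}k\Big)\Big\}.
\]

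We first check that the convex body $K$ is almost isotropic. Let $K_0$ be the body obtained for $w=0$, and let $(X,Z)$ be uniform on $K_0$. Then $X/k$ consists of the first $m$ coordinates of a Dirichlet vector with parameters $(1,\dots,1,k+1)$. Moreover, $Z=(1-\sum_iX_i/k)U$ with $U$ as in \eqref{eq:cube} and independent of $X$. It follows that $0\le\E X_i\le1$, that the covariance of $(X,Z)$ is $\id+o(1)$ in operator norm, and that $\Pro(\sum_iX_i>2m)\le e^{-cm}$. Now $K_0\cap\{r\le2m\}\subseteq K\subseteq K_0$, and $K_0$ has diameter $O(n)$. So the barycenter $a$ and the covariance $A$ of $K$ satisfy $|a|\le2\sqrt m$ and $\|A-\id\|\to0$. Let $K_n:=A^{-1/2}(K-a)$.

Fix a continuity point $\lambda>0$ of $\psi$, and write $(u,v):=A^{-1/2}\lambda sG/\sqrt n\in\R^m\times\R^k$ and $y:=\max_iu_i$. By the symmetries of $K$, the matrix $A$ is scalar on $\R^k$, on the line through $(1,\dots,1)\in\R^m$, and on the orthogonal complement of this line in $\R^m$. Therefore, in probability,
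\[
yb/s\to\lambda,\qquad\|u\|_\infty=O(s/b),\qquad|v|^2/s^2\to\lambda^2,\qquad\sum_iv_i^4=o(s^2).
\]
Also $\langle a,(u,v)\rangle=o(s^2)$, and $\int(1-V/k)_+^k\,\dint x\in[e^{-2m},1]$. Hence $L_n(\lambda)=s^{-2}\log S+o(1)$, where
\[
S:=\int_{[0,\infty)^m}e^{\langle u,x\rangle}\Big(1-\frac{V(x)}{k}\Big)_+^k\,\E_Ue^{(1-V(x)/k)\langle v,U\rangle}\,\dint x.
\]

For an upper bound put $\lambda_n:=(y-1)b/s+\rho$, so that $\lambda_n\to\lambda$. If $r=2m+\tau sb$ with $\tau\ge0$, then
\[
\langle u,x\rangle-V(x)\le2my+s^2\big(\tau\lambda_n-\psi^*(\tau)\big)\le2my+s^2\psi(\lambda_n).
\]
The last bound also holds for $r\le2m$. The integrand vanishes outside $[0,k]^m$, so \eqref{eq:cube} gives $\log S\le s^2(\lambda^2/2+\psi(\lambda_n)+o(1))$.

For a lower bound fix $\tau\ge0$ with $w(\tau)<\infty$, and integrate only over $\tau sb\,e_i+[0,1]^m$, where $u_i=y$. On this set $V\le\tau sb+m+s^2w(\tau)=O(s^2)=o(k)$ and $\langle u,x\rangle\ge y\tau sb-m\|u\|_\infty$. By \eqref{eq:cube},
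\[
\log S\ge s^2\big(\lambda^2/2+\tau\lambda-\psi^*(\tau)-o(1)\big).
\]
Taking the supremum over $\tau$, we obtain $L_n\to\lambda^2/2+\psi$. Proposition \ref{prop:criterion} and \eqref{eq:dual} complete the proof.\hfill$\Box$

\section{Preliminaries}\label{sec:prelim}

\subsection{General notation}

We write $|\cdot|$ and $\langle\cdot,\cdot\rangle$ for the Euclidean norm and scalar product of vectors, matrices and tensors, and $\|\cdot\|$ for the operator norm. If $S$ is a symmetric tensor, $S(u)$ is obtained by inserting the vector $u$ into one slot. We put $S_k:=S(e_k)$ and $S_{kl}:=S_k(e_l)$. Constants $C,c>0$ are absolute unless stated otherwise, and may change from line to line. All log-concave measures are assumed to have densities.

\subsection{Cumulants of log-concave measures}

Let $A$, $T$ and $Q$ be the cumulant tensors of orders $2$, $3$ and $4$ of a log-concave measure, that is, the derivatives at $0$ of its log-Laplace transform. We use the following two results.

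\begin{proposition}[\cite{BKL}]\label{prop:bkl}
If the measure is isotropic, then $|T(u)|+|Q(u)|\le C|u|$ for all $u\in\R^n$.
\end{proposition}

In general, let $\widehat T$ be the third cumulant of the isotropic image under $A^{-1/2}$. Then
\begin{equation}\label{eq:hat}
T(u)=A^{1/2}\,\widehat T(A^{1/2}u)\,A^{1/2}.
\end{equation}
A similar formula holds for $Q$. Since $\sum_k|T_ku|^2=|T(u)|^2$, we get
\begin{equation}\label{eq:cum}
|T(u)|^2\le C\|A\|^3|u|^2,\qquad\sum_kT_k^2\le C\|A\|^3\id,\qquad|Q(u)|^2\le C\|A\|^4|u|^2.
\end{equation}

\begin{proposition}[{\cite[Section 2, Theorem 2.5]{Le}}]\label{prop:letwin}
Let $\mu$ be isotropic with density $e^{-V}\mathbf 1_K$, where $K$ is bounded, open and convex, and $V$ is smooth and convex near $\overline K$. There is a smooth convex function $\phi$ with bounded gradient and Hessian, such that $e^{-\phi}$ is the density of a random vector $Y$ and $X:=\nabla\phi(Y)$ has law $\mu$. The matrix $\tau:=\nabla^2\phi(Y)$ satisfies $\E\tau=\id$ and $\E\Tr(B\tau B\tau)\le2\Tr B^2$ for all symmetric matrices $B$.
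\end{proposition}

The constant $4$ in the next lemma is what produces the constant in $b_n$. Its first step, for $B=\id$, is due to Chen and Klartag \cite{CK}.

\begin{lemma}\label{lem:four}
For an isotropic log-concave measure, any real $n\times n$ matrix $N$ and any $w_1,\dots,w_n\in[0,1]$, we have $\sum_jw_j\Tr(T_jNT_jN)\le4|N|^2$.
\end{lemma}

\begin{proof}
By approximation we may assume that Proposition \ref{prop:letwin} applies. Integration by parts gives $T_{ijk}=\E[\tau_{ik}X_j]+\E[\tau_{jk}X_i]$. Combining this identity with its two cyclic shifts yields $T_k=2\E[(\tau-\id)X_k]$. The $X_k$ are orthonormal in $L^2$. So for $B\ge0$, Bessel's inequality gives
\[
\sum_k\Tr(T_kBT_kB)=\sum_k|B^{1/2}T_kB^{1/2}|^2\le4\,\E|B^{1/2}(\tau-\id)B^{1/2}|^2\le4|B|^2.
\]
The map $\mathcal T(S):=\sum_kT_kST_k$ is self-adjoint on the symmetric matrices. Diagonalizing $S$ shows that $|\langle\mathcal TS,S\rangle|\le\langle\mathcal TB,B\rangle$ with $B=(S^2)^{1/2}$. Hence $\mathcal T$ has norm at most $4$.

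Let $N=\sum_a\sigma_au_av_a^*$ be a singular value decomposition. Put $B:=\sum_a\sigma_au_au_a^*$ and $B':=\sum_a\sigma_av_av_a^*$. Then
\[
\Tr(T_jNT_jN)=\sum_{a,a'}\sigma_a\sigma_{a'}\langle v_a,T_ju_{a'}\rangle\langle v_{a'},T_ju_a\rangle\le\sum_{a,a'}\sigma_a\sigma_{a'}\langle v_a,T_ju_{a'}\rangle^2=\Tr(T_jBT_jB').
\]
The right-hand sides are non-negative, and their sum is $\langle\mathcal TB,B'\rangle\le4|N|^2$.
\end{proof}

\begin{lemma}\label{lem:tilt}
Let $\Lambda$ be the log-Laplace transform of a compactly supported isotropic log-concave measure. Then $|\log\nabla^2\Lambda(\theta)|^2\le C\langle\theta,\nabla\Lambda(\theta)\rangle$ for all $\theta\in\R^n$.
\end{lemma}

\begin{proof}
Put $A(r):=\nabla^2\Lambda(r\theta)$. Exponential tilts are log-concave, so \eqref{eq:hat} and Proposition \ref{prop:bkl} give $|A^{-1/2}A'A^{-1/2}|\le C\langle A\theta,\theta\rangle^{1/2}$. Also $\frac{\dint}{\dint r}|\log A|^2=2\langle\log A,A^{-1/2}A'A^{-1/2}\rangle$ and $A(0)=\id$. Thus $|\log A(1)|\le C\int_0^1\langle A\theta,\theta\rangle^{1/2}\,\dint r$. Now apply the Cauchy-Schwarz inequality, using $\int_0^1\langle A\theta,\theta\rangle\,\dint r=\langle\theta,\nabla\Lambda(\theta)\rangle$.
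\end{proof}

\subsection{Densities and Legendre-Fenchel transforms}

An isotropic log-concave density $f$ on $\R^d$ satisfies $c^d\le f(0)\le\sup f\le C^d$, see \cite{BGVV}. The last inequality is the slicing theorem \cite{KLs}; for fixed $d$ the classical bounds would suffice. The following comparison is standard.

\begin{lemma}\label{lem:density}
Let $f=e^{-V}$ be an upper semi-continuous isotropic log-concave density on $\R^d$ with log-Laplace transform $\Lambda$. For $\eps\in(0,1)$ and $x\in\R^d$,
\[
\Lambda^*((1-\eps)x)-C_\eps d\le(1-\eps)V(x)\le\Lambda^*(x)+C_\eps d.
\]
\end{lemma}

\begin{proof}
Since $f(\eps y)\ge f(y)^\eps f(0)^{1-\eps}$, we have $\int f^\eps\le e^{C_\eps d}$. Hence $\Lambda((1-\eps)u)\le(1-\eps)V^*(u)+C_\eps d$, and the right inequality follows by duality. For the left one, substitute $(1-\eps)x+\eps y$ in the integral defining $\Lambda(u)$. This gives
\[
\Lambda(u)\ge(1-\eps)(\langle u,x\rangle-V(x))+d\log\eps+\log\int e^{\eps\langle u,y\rangle}f(y)^\eps\,\dint y.
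\]
By Jensen's inequality the last integral is at least $(\sup f)^{\eps-1}$.
\end{proof}

\subsection{Stochastic localization}

We refer to \cite{KL} for the facts in this subsection. Let $\nu$ be a compactly supported log-concave probability measure, and put
\[
\Lambda_t(\theta):=\log\int e^{\langle\theta,x\rangle-t|x|^2/2}\,\nu(\dint x).
\]
The first four derivatives $a,A,T,Q$ of $\Lambda_t$ in $\theta$ are bounded. They are the cumulants of the log-concave probability measure $\nu_{t,\theta}$ proportional to $e^{\langle\theta,x\rangle-t|x|^2/2}\nu(\dint x)$, and $A\le\id/t$. Let $W$ be a standard Brownian motion, and let $\dint\theta_t=a(t,\theta_t)\,\dint t+\dint W_t$ with $\theta_0=0$. Write $a_t=a(t,\theta_t)$ and $A_t=A(t,\theta_t)$. Then
\begin{equation}\label{eq:sde}
\dint a_t=A_t\,\dint W_t,\quad\dint A_t=\sum_kT_k\,\dint W_{t,k}-A_t^2\,\dint t,\quad\dint\Lambda_t(\theta_t)=\langle a_t,\dint W_t\rangle+\tfrac12|a_t|^2\,\dint t.
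\end{equation}
The process $(\theta_t)$ has the law of $(tX+B_t)$ with $X\sim\nu$, and $\nu_{t,\theta}$ is the conditional law of $X$ given $tX+B_t=\theta$. In particular, $\theta_t$ has density $e^{-U}$, where
\begin{equation}\label{eq:U}
U(\theta)=\frac{|\theta|^2}{2t}-\Lambda_t(\theta)+\text{const},\qquad\text{so that}\qquad\nabla^2U\le\frac{\id}{t}.
\end{equation}
Given the past up to time $t$, the future covariance process is that of $\nu_{t,\theta_t}$.

\section{The case of Gaussian projections}\label{sec:gauss}

In this section we prove the following, taking Theorem \ref{thm:cov} for granted.

\begin{proposition}\label{prop:gauss}
Every subsequence of $(\mu_n)$ has a further subsequence along which $L_n\to\lambda^2/2+\psi$ for some $\psi\in\Psi_\rho$.
\end{proposition}

\subsection{Existence of a deterministic limit}

For $p\ge1$ let $N_p$ be the gauge of the closed convex set $\{\Lambda_n\le p\}$. By Borell's lemma this set contains a centered ball of radius $c$. So $N_p$ is sublinear and $C$-Lipschitz. For rational $q>0$ and large $n$ put
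\[
\mathcal N_q:=\frac{s}{\sqrt n}N_{qs^2},\qquad e_n(q):=\E\,\mathcal N_q(G).
\]
Gaussian concentration gives
\begin{equation}\label{eq:conc}
\Pro\big(|\mathcal N_q(G)-e_n(q)|>\delta\big)\le2e^{-c\delta^2n/s^2}\longrightarrow0,\qquad\delta>0.
\end{equation}
Moreover, $L_n(\lambda)\le q$ if and only if $\mathcal N_q(G)\le1/\lambda$. It follows that $L_n\to\ell$ if and only if, for all continuity points $\lambda>0$ of $\ell$ and all rational $q>0$,
\begin{equation}\label{eq:star}
\ell(\lambda)<q\ \Rightarrow\ \limsup_ne_n(q)\le1/\lambda,\qquad\ell(\lambda)>q\ \Rightarrow\ \liminf_ne_n(q)\ge1/\lambda.
\end{equation}
For the ``if'' part, apply \eqref{eq:star} at continuity points slightly to the right and to the left of $\lambda$.

Pass to a subsequence along which $e_n(q)\to e(q)\in[0,\infty]$ for all rational $q>0$. The function $e$ is non-increasing, so $\ell(\lambda):=\inf\{q:e(q)\le1/\lambda\}$ satisfies \eqref{eq:star}. Thus $L_n\to\ell$. Put $\psi:=\ell-\lambda^2/2$ and $\bar\lambda:=\sup\{\lambda:\ell(\lambda)<\infty\}$.

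We may assume that every $\mu_n$ has compact support. Indeed, condition $\mu_n$ on a ball of radius $R$ and make it isotropic again. As $R\to\infty$, the log-Laplace transforms converge to $\Lambda_n$ in the interior of its domain, and their lower limit is at least $\Lambda_n$ everywhere. Hence the gauges $N_p$ converge pointwise, and by dominated convergence so do their Gaussian means. A sufficiently large $R=R_n$ changes $e_n(q)$ by at most $1/n$ for the first $n$ rationals $q$, and this preserves \eqref{eq:star}.

\subsection{Convexity of $\psi$}

Lemma \ref{lem:tilt} shows that a moderate tilt leaves most eigenvalues of the covariance close to $1$. The next lemma rules out that the direction of the tilt is among the exceptional ones. We drop the index $n$ from $\mu_n$ and $\Lambda_n$.

\begin{lemma}\label{lem:curv}
Let $\sigma>0$, $\Sigma:=\nabla^2\Lambda(\sigma G)$ and $P:=\langle\sigma G,\nabla\Lambda(\sigma G)\rangle$. Then
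\[
\E\big(|G|^2-\langle\Sigma G,G\rangle\big)_+\le Cn\big(\E\min\{1,P/n\}+\sigma\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Put $R:=(\id+\Sigma)^{-1}$ and $D:=(2R-\id)^2$. For $x>0$ we have $1-x\le2\frac{|1-x|}{1+x}$ and $(\frac{1-x}{1+x})^2\le\min\{1,\log^2x\}$. Together with Lemma \ref{lem:tilt} this gives
\[
|G|^2-\langle\Sigma G,G\rangle\le2|G|\langle DG,G\rangle^{1/2},\qquad\Tr D\le\min\{n,CP\}.
\]
Gaussian integration by parts yields $\E\langle DG,G\rangle=\E\Tr D+\E\sum_k\langle(\partial_kD)G,e_k\rangle$, where $\partial_k=\partial/\partial G_k$. We have $\partial_kR=-\sigma RT_kR$ with $T=\nabla^3\Lambda(\sigma G)$. So the last sum is a combination of three terms of the form
\[
\sigma\langle T(R^iG),R^j\rangle=\sigma\big\langle\widehat T(\Sigma^{1/2}R^iG),\Sigma^{1/2}R^j\Sigma^{1/2}\big\rangle,\qquad i,j\in\{1,2\}.
\]
Since $\|\Sigma^{1/2}R\|\le1$ and $\|\Sigma R\|\le1$, each is at most $C\sigma|G|\sqrt n$ in absolute value. The Cauchy-Schwarz inequality finishes the proof.
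\end{proof}

Let $0<\lambda<\lambda'<\bar\lambda$, with $\lambda'$ a continuity point of $\ell$, and take $\sigma=\lambda s/\sqrt n\to0$. Then $L_n''(\lambda)=\langle\Sigma G,G\rangle/n$. By convexity,
\[
P=s^2\lambda L_n'(\lambda)\le s^2\lambda L_n(\lambda')/(\lambda'-\lambda),
\]
so $P/n\to0$ in probability. Lemma \ref{lem:curv} gives $\E(1-L_n''(\lambda))_+\to0$. By dominated convergence, $\int_0^{\lambda'}(1-L_n'')_+\to0$ in probability. Since $L_n(0)=L_n'(0)=0$, the function $L_n(\lambda)-\lambda^2/2$ differs from the non-negative convex function
\[
\lambda\longmapsto\int_0^\lambda(\lambda-\tau)(L_n''(\tau)-1)_+\,\dint\tau
\]
by a quantity that tends to zero in probability, uniformly on $[0,\lambda']$. As $\ell$ is monotone, $\psi$ is non-negative and convex on $[0,\bar\lambda)$. It is infinite beyond $\bar\lambda$. Changing its value at $\bar\lambda$ if necessary, we make it lower semi-continuous.

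\subsection{The function $\psi$ vanishes on $[0,\rho]$}

Stochastic localization controls integrals that contain a Gaussian factor. The next lemma removes this factor. For $t>0$ put
\[
\Phi_t(\xi):=\sup_{w\in\R^n}\log\int e^{\langle\xi,x\rangle-t|x-w|^2/2}\,\mu(\dint x).
\]

\begin{lemma}\label{lem:remove}
For every $\eps\in(0,1)$ there is $t_0>0$, depending only on $\eps$, such that
\[
\Lambda(\theta)\le\Phi_t((1+\eps)\theta)+(1+\eps)tn/2\qquad\text{for all }t\le t_0,\ \theta\in\R^n.
\]
\end{lemma}

\begin{proof}
Let $\mu_\theta$ be the exponential tilt of $\mu$ by $\theta$, let $z$ be its barycenter, and put $P:=\langle\theta,z\rangle\ge0$. Choose coordinates in which its covariance is $\diag(\sigma_1,\dots,\sigma_n)$. We bound the supremum over $w$ from below by an average of the integrals. Take $w_i=z_i$ if $\sigma_i\le1/t$, and independent $w_i\sim\mathcal N(z_i,\sigma_i)$ otherwise. In the second case,
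\[
\E e^{-t(x_i-w_i)^2/2}=(1+t\sigma_i)^{-1/2}\exp\Big(-\frac{t(x_i-z_i)^2}{2(1+t\sigma_i)}\Big).
\]
Jensen's inequality with respect to $\mu_\theta$ now gives
\[
\Phi_t((1+\eps)\theta)\ge\Lambda(\theta)+\eps P-\frac12\sum_i\omega(\sigma_i),\qquad\omega(\sigma):=\begin{cases}t\sigma,&\sigma\le1/t,\\1+\log(1+t\sigma),&\sigma>1/t.\end{cases}
\]
We claim that $\omega(\sigma)\le(1+\eps)t+o(1)\log^2\sigma$ as $t\to0$, uniformly in $\sigma$. This is trivial for $\sigma\le1+\eps$. On $[1+\eps,1/t]$ the function $\sigma/\log^2\sigma$ is largest at an endpoint. For $\sigma>1/t$ we have $\omega(\sigma)\le1+\log\sigma$. This proves the claim. By Lemma \ref{lem:tilt}, $\sum_i\omega(\sigma_i)\le(1+\eps)tn+2\eps P$ once $t$ is small.
\end{proof}

Fix $0<\lambda<\rho$ with $q:=\lambda^2/2$ rational, and fix $\eps\in(0,1)$. Put $t:=\lambda^2s^2/n$ and $p:=qs^2=tn/2$. Then $t\to0$ and $2t\log n\to\lambda^2/\rho^2<1$. Run stochastic localization from $\mu$. We shall bound
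\[
\bar N:=\E N_p(W_t)=\lambda e_n(q).
\]
By \eqref{eq:sde},
\[
\xi:=\theta_t-ta_t=W_t-\int_0^trA_r\,\dint W_r.
\]
The function $w\mapsto\Lambda_t(\xi+tw)-t|w|^2/2$ is concave because $A\le\id/t$, and its gradient vanishes at $w=a_t$. Therefore $\Phi_t(\xi)=\Lambda_t(\theta_t)-t|a_t|^2/2$. As $(a_r)$ is a martingale, \eqref{eq:sde} gives
\[
\E\Phi_t(\xi)=\frac12\int_0^t\E|a_r|^2\,\dint r-\frac t2\E|a_t|^2\le0.
\]
On the other hand, $\Phi_t\ge-p$ everywhere, by Jensen's inequality with $w=0$. By Markov's inequality, $\Phi_t(\xi)\le\eps p$ with probability at least $\eps/2$. On this event Lemma \ref{lem:remove} gives $\Lambda(\xi/(1+\eps))\le(1+2\eps)p$, and so
\begin{equation}\label{eq:xi}
N_p(\xi)\le(1+\eps)(1+2\eps).
\end{equation}

By Theorem \ref{thm:cov} there is a constant $M$ such that $\varsigma:=\inf\{r:\|A_r\|>M\}$ is at least $t$ with probability $1-o(1)$. On that event $W_t=\xi+\zeta$, where $\zeta:=\int_0^{t\wedge\varsigma}rA_r\,\dint W_r$. Let $W'$ be an independent Brownian motion, and add to $\zeta$ the integral
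\[
\int_0^t\big(t^2M^2\id-r^2A_r^2\mathbf 1_{\{r<\varsigma\}}\big)^{1/2}\,\dint W'_r.
\]
This integral is centered given $W$, and by L\'evy's characterization the sum has the law of $tMW_t$. So $\E N_p(\zeta)\le tM\bar N$ by Jensen's inequality. In particular, $N_p(\zeta)\le\sqrt t\,\bar N$ with probability $1-o(1)$. By \eqref{eq:conc}, also $N_p(W_t)\ge\bar N-\eps$ with probability $1-o(1)$.

For large $n$ these three events and \eqref{eq:xi} have a common point. Subadditivity of $N_p$ then gives
\[
\bar N-\eps\le(1+\eps)(1+2\eps)+\sqrt t\,\bar N.
\]
Since $\eps$ is arbitrary, $\limsup e_n(q)\le1/\lambda$. By \eqref{eq:star}, $\ell(\lambda')\le\lambda^2/2$ at all continuity points $\lambda'<\lambda$. Letting $\lambda\downarrow\lambda'$, we get $\psi=0$ on $[0,\rho)$, and lower semi-continuity takes care of the endpoint. This proves Proposition \ref{prop:gauss}.\hfill$\Box$

\section{The case of uniform random projections}\label{sec:uniform}

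\begin{proof}[Proof of Proposition \ref{prop:criterion}]
As in \cite{KPT}, we realize $I$ as $\Gamma(\Gamma^*\Gamma)^{-1/2}$, where $\Gamma$ is an $n\times d$ matrix with independent standard Gaussian entries. Fix a rational $q>0$ and $\delta\in(0,1/2)$. Take a $\delta$-net of the unit sphere of $\R^d$ with at most $(3/\delta)^d$ points. Since $d=o(n/s^2)$, \eqref{eq:conc} shows that $|\mathcal N_q(\Gamma u)-e_n(q)|\le\delta$ on the net with probability $1-o(1)$. By sublinearity we then have, for all unit vectors $u$,
\[
e_n(q)-\delta-\delta\,\frac{e_n(q)+\delta}{1-\delta}\le\mathcal N_q(\Gamma u)\le\frac{e_n(q)+\delta}{1-\delta}.
\]
Also $\|\Gamma^*\Gamma/n-\id\|\to0$ in probability. Hence
\[
\sup_{|u|=1}\frac{|\mathcal N_q(\sqrt n\,Iu)-e_n(q)|}{1+e_n(q)}\longrightarrow0\qquad\text{in probability}.
\]
Put $\widetilde L_n(u):=s^{-2}\Lambda_n(sIu)$. Then $\widetilde L_n(u)\le q$ if and only if $\mathcal N_q(\sqrt n\,Iu)\le1$. By \eqref{eq:star}, the infimum $\ell_n^-(\lambda)$ and the supremum $\ell_n^+(\lambda)$ of $\widetilde L_n$ over $\{|u|=\lambda\}$ both tend to $\ell(\lambda)$ in probability, at every continuity point $\lambda$.

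Fix $R>0$. Choose $0=\lambda_0<\lambda_1<\dots<\lambda_k$ with gaps at most $\delta$, where $\lambda_1,\dots,\lambda_k$ are continuity points and $\lambda_k>2R$. Since $\ell(\lambda_k)>R\lambda_k$, convexity gives $\widetilde L_n(u)\ge R|u|$ for all $|u|\ge\lambda_k$, with probability $1-o(1)$. As $\widetilde L_n$ is non-decreasing along rays, we then have
\[
\max_{i<k}\big(\lambda_i|x|-\ell_n^+(\lambda_i)\big)\le\widetilde L_n^*(x)\le\max_{i<k}\big(\lambda_i|x|-\ell_n^-(\lambda_i)\big)+\delta R,\qquad|x|\le R.
\]
The same inequalities hold for $\ell^*(|x|)$, with $\ell$ in place of $\ell_n^\pm$. Thus $\sup_{|x|\le R}|\widetilde L_n^*(x)-\ell^*(|x|)|\to0$ in probability.

Finally, $f_n$ is isotropic and log-concave. For $V_n(x):=-s^{-2}\log f_n(sx)$, Lemma \ref{lem:density} reads
\[
\widetilde L_n^*((1-\eps)x)-C_\eps d/s^2\le(1-\eps)V_n(x)\le\widetilde L_n^*(x)+C_\eps d/s^2.
\]
Since $d=o(s^2)$ and $\ell^*$ is finite and continuous, the claim follows by letting $\eps\to0$.
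\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
Combine Propositions \ref{prop:gauss} and \ref{prop:criterion} with \eqref{eq:dual}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ldp}]
The measure $\mu_n^I$ has density $s^de^{-s^2V_n}$. Along a further subsequence, almost surely $V_n\to J(|\cdot|)$ locally uniformly. This gives the lower bound for open sets and the upper bound for compact sets. If $J\equiv0$, the upper bound for closed sets is trivial. Otherwise $J(R)>0$ for some $R$, and convexity gives $V_n(x)\ge J(R)|x|/(2R)$ for all $|x|\ge R$ and large $n$. This implies exponential tightness. The converse follows from Theorem \ref{thm:main}(a) and the uniqueness of rate functions.
\end{proof}

\section{The covariance process: Proof of Theorem \ref{thm:cov}}\label{sec:cov}

Put $\eta:=\eps/10$, $t_*:=(1-\eps)/(2\log n)$ and $\beta:=1/t_*$. In this section constants may depend on $\eps$, and $n$ is large.

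\subsection{The potential}

The tilt of the standard exponential distribution by $\theta$ has variance $x=(1-\theta)^{-2}$. This suggests measuring eigenvalues on the scale $1-x^{-1/2}$. We use a smoothed version. For an even integer $\gamma\ge2$ let
\[
g(x):=\frac12\int_0^x(1+y^\gamma)^{-3/(2\gamma)}\,\dint y,\qquad x\ge0.
\]
Then $0\le g\le3/2$, $0<g'\le1/2$, $-C\le g''\le0$ and $4x^3g'(x)^2\le1$. As $\gamma\to\infty$, we have $g(\infty)-g(1)\to1$. Fix $\gamma$, then $M>1$, then $\delta>0$, such that
\begin{equation}\label{eq:choice}
g(M)-g(1)\ge1-\eta,\qquad4(y+3\delta)^3g'((y-\delta)_+)^2\le1+\eta\quad\text{for }y\in[0,2M].
\end{equation}
Define $F:=e^{\beta g}$, $\varphi:=\sqrt F$ and $\chi:=g'\varphi$. Then $1\le F\le n^6$, $\varphi'=\beta\chi/2$ and $F'=\beta\varphi\chi$. We write $f[x,y]:=(f(x)-f(y))/(x-y)$, with $f[x,x]:=f'(x)$, and put
\[
\kappa(x,y):=\varphi[x,y]\,\frac{\chi(x)+\chi(y)}2\ge0.
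\]
The product rule for divided differences gives
\begin{equation}\label{eq:product}
F'[x,y]=\beta\big(2\kappa(x,y)+g'[x,y]\varphi(x)\varphi(y)\big)\le2\beta\kappa(x,y).
\end{equation}

Now restrict all arguments to $[0,2M]$, where $g'$ is bounded below. For large $\beta$ the function $\chi$ is convex there, and $0\le\chi'\le g'\varphi'$. Hence
\begin{equation}\label{eq:chi1}
\chi[x,y]^2\le g'(x\wedge y)^2\varphi[x,y]^2\le\frac\beta2\,g'(x\wedge y)^2\kappa(x,y).
\end{equation}
We also have
\begin{equation}\label{eq:gap}
|\chi'(x)|+|\chi''(x)|\le C\beta^2\varphi(x)\le C\varphi(z)\qquad\text{if }x\le z-\delta/2.
\end{equation}
This implies
\begin{equation}\label{eq:chi2}
|\chi[x,y]|\le C\varphi(z)\qquad\text{if }x\le z\text{ and }y\le z-\delta.
\end{equation}
Indeed, either $x\ge y+\delta/2$, and the denominator is bounded below, or $x,y\le z-\delta/2$, and \eqref{eq:gap} applies. Using \eqref{eq:choice} and \eqref{eq:chi1} for $|x-y|\le\delta$, and \eqref{eq:chi2} otherwise, we obtain
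\begin{equation}\label{eq:chi3}
4(y+3\delta)^3\chi[x,y]^2\le(1+\eta)\frac\beta2\,\kappa(x,y)+C\big(F(x)+F(y)\big).
\end{equation}

\subsection{A pointwise estimate}

Let $\nu$ be compactly supported and log-concave, and fix $t>0$. We regard $A$, $T_k=\partial_kA$ and $Q_{kl}=\partial_lT_k$ as functions of $\theta$. Define
\[
Z:=\Tr F(A),\qquad v_k:=T_k\,\chi(A),\qquad Y:=\sum_k\langle\partial_k\varphi(A),v_k\rangle.
\]
The sums below do not depend on the choice of orthonormal basis. At a given $\theta$ we use one in which $A=\diag(\lambda_1,\dots,\lambda_n)$. By the Daleckii-Krein formula, $(\partial_kf(A))_{im}=f[\lambda_i,\lambda_m]T_{imk}$ for smooth $f$. Thus
\[
Y=\sum_{i,m,k}\kappa(\lambda_i,\lambda_m)T_{imk}^2\ge0.
\]

\begin{lemma}\label{lem:pointwise}
At every $\theta$ with $\|A\|\le2M$,
\[
\sum_k|v_k|^2\le CZ\qquad\text{and}\qquad\sum_{k,l}\langle\partial_lv_k,\partial_kv_l\rangle\le(1+2\eta)\frac\beta2\,Y+CZ.
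\]
\end{lemma}

\begin{proof}
By \eqref{eq:cum}, both $\sum_k|v_k|^2=\sum_m\chi(\lambda_m)^2|T_m|^2$ and $\sum_{k,l}|Q_{kl}\chi(A)|^2$ are at most $CZ$. We shall also use that $\sum_j|T_jN|^2\le C|N|^2$ for every matrix $N$.

Define matrices $B^m$ by $B^m_{il}:=\chi[\lambda_i,\lambda_m]T_{iml}$. By \eqref{eq:chi1}, $\sum_m|B^m|^2\le\beta Y$. We have $\partial_lv_k=Q_{kl}\chi(A)+T_k\partial_l\chi(A)$. The symmetry of $T$ gives the key identity
\[
\big(T_k\partial_l\chi(A)\big)_{jm}=\sum_iT_{kji}B^m_{il}=(T_jB^m)_{kl}.
\]
By the Cauchy-Schwarz inequality, therefore,
\begin{equation}\label{eq:mainterm}
\sum_{k,l}\langle\partial_lv_k,\partial_kv_l\rangle\le\sum_{j,m}\Tr(T_jB^mT_jB^m)+C\sqrt{\beta YZ}+CZ.
\end{equation}

We now discard all indices whose eigenvalue lies well above $\lambda_m$. Let $r_m:=\delta\lceil\lambda_m/\delta\rceil$. Let $P_m$ be the projection onto the span of the $e_i$ with $\lambda_i\le r_m+\delta$, and put $N^m:=P_mB^mP_m$. A non-zero entry $(i,l)$ of $B^m-N^m$ has $\lambda_i\vee\lambda_l>\lambda_m+\delta$. So \eqref{eq:chi2} with $z=\lambda_i\vee\lambda_l$ gives
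\[
\sum_m|B^m-N^m|^2\le C\sum_{i,m,l}\big(F(\lambda_i)+F(\lambda_l)\big)T_{iml}^2\le CZ.
\]
Hence \eqref{eq:mainterm} remains true with $N^m$ in place of $B^m$. We split the sum according to the size of $\lambda_j$.

\smallskip
\noindent\emph{Terms with $\lambda_j\le r_m+2\delta$.} Put $\widehat N:=A^{1/2}N^mA^{1/2}$, so that $|\widehat N|\le(r_m+\delta)|B^m|$. By \eqref{eq:hat},
\[
\Tr(T_jN^mT_jN^m)=\lambda_j\Tr(\widehat T_j\widehat N\widehat T_j\widehat N).
\]
For each $m$ apply Lemma \ref{lem:four}, with weights $\lambda_j/(r_m+2\delta)$ for the indices in question and $0$ for the others. By \eqref{eq:chi3}, the terms add up to at most
\[
\sum_m4(\lambda_m+3\delta)^3|B^m|^2\le(1+\eta)\frac\beta2\,Y+CZ.
\]

\smallskip
\noindent\emph{Terms with $\lambda_j>r_m+2\delta$.} Fix $j$ and a value $r<\lambda_j-2\delta$ of $r_m$. For $y\in[r-\delta,r]$ let
\[
D(y):=\diag\big(\chi[\lambda_i,y]\,\mathbf 1_{\{\lambda_i\le r+\delta\}}\big)_{i}.
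\]
By \eqref{eq:gap}, $\|D(y)\|+\|D'(y)\|\le C\varphi(\lambda_j)$. If $r_m=r$, then $N^m=D(\lambda_m)T_mP_m$, and so
\[
\Tr(T_jN^mT_jN^m)\le|T_jD(\lambda_m)T_m|^2\le2|T_jD(r)T_m|^2+2\delta\int_{r-\delta}^r|T_jD'(y)T_m|^2\,\dint y.
\]
For a matrix $D$ that does not depend on $m$, \eqref{eq:cum} gives $\sum_m|T_jDT_m|^2\le C|T_jD|^2\le C\|D\|^2$. Thus the terms with given $j$ and $r$ add up to at most $CF(\lambda_j)$. There are at most $C$ values of $r$, so the total is at most $CZ$.

\smallskip
It remains to note that $C\sqrt{\beta YZ}\le\eta\beta Y/2+C'Z$.
\end{proof}

\subsection{Growth of the potential}

\begin{lemma}\label{lem:step}
There is an integer $k_0$, depending only on $\eps$, such that the following holds with $h:=t_*/k_0$ for large $n$. If $\nu$ is compactly supported and log-concave with $\|A_0\|\le M$, then
\[
\Pro\Big(\sup_{t\le h}\|A_t\|\ge2M\Big)\le n^{-100},\qquad\E\Tr F(A_h)\le e^{(1+3\eta)\beta^2h/2}\Tr F(A_0).
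\]
\end{lemma}

\begin{proof}
Until $\|A_t\|$ reaches $2M$, we have $\sum_kT_k^2\le C\id$ and, by \eqref{eq:sde}, $A_t\le A_0+\int_0^t\sum_kT_k\,\dint W_k$. The exponential inequality for matrix martingales (see \cite{KL}) bounds the first probability by $ne^{-c/h}$. Since $1/h\ge2k_0\log n$, this is at most $n^{-100}$ for large $k_0$.

Let $0<t\le h$, and evaluate $Y$, $Z$ and $v_k$ at $\theta_t$. It\^o's formula and \eqref{eq:product} give
\begin{equation}\label{eq:ito}
\frac{\dint}{\dint t}\E Z=\frac12\,\E\sum_{i,m,k}F'[\lambda_i,\lambda_m]T_{imk}^2-\E\Tr\big(F'(A)A^2\big)\le\beta\,\E Y.
\end{equation}
We now integrate by parts against the density $e^{-U}$ from \eqref{eq:U}. No boundary terms arise, because this density has Gaussian tails, while $\varphi(A)$, $v_k$ and their derivatives are bounded. With the matrix-valued divergence $\mathcal D:=\sum_k(v_k\,\partial_kU-\partial_kv_k)$ we get
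\[
\E Y=\E\langle\varphi(A),\mathcal D\rangle\le(\E Z)^{1/2}\big(\E|\mathcal D|^2\big)^{1/2}.
\]
The Bochner identity, applied to each matrix entry, and \eqref{eq:U} give
\[
\E|\mathcal D|^2=\E\sum_{k,l}\Big(\partial_{kl}U\,\langle v_k,v_l\rangle+\langle\partial_lv_k,\partial_kv_l\rangle\Big)\le\frac1t\,\E\sum_k|v_k|^2+\E\sum_{k,l}\langle\partial_lv_k,\partial_kv_l\rangle.
\]

On the event $\{\|A_t\|\le2M\}$ we apply Lemma \ref{lem:pointwise}. On its complement we use that both sums are at most $n^8(1+\|A_t\|)^6$, by \eqref{eq:cum} and the bounds $\chi\le n^3$ and $|\chi'|\le C\beta n^3$. Now $\|A_t\|\le\int|x-a_0|^2\,\nu_{t,\theta_t}(\dint x)$, so Jensen's inequality and Borell's lemma give $\E(1+\|A_t\|)^{12}\le Cn^{12}$. The complement therefore contributes at most $Cn^{8+6-50}\le1\le\E Z$ to each of the two expectations. Since $Y\ge0$ everywhere, we arrive at
\[
(\E Y)^2\le\E Z\Big((1+2\eta)\frac\beta2\,\E Y+\frac Ct\,\E Z\Big).
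\]
Hence $\E Y\le\big((1+2\eta)\beta/2+Ct^{-1/2}\big)\E Z$. Inserting this into \eqref{eq:ito} and integrating, we get
\[
\log\frac{\E\Tr F(A_h)}{\Tr F(A_0)}\le(1+2\eta)\frac{\beta^2h}2+C\beta\sqrt h.
\]
As $\beta^2h=\beta/k_0\to\infty$, the last term is eventually smaller than $\eta\beta^2h/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cov}]
Let $\varsigma$ be the first integer $i\ge0$ with $\|A_{ih}\|>M$. By Lemma \ref{lem:step} and the Markov property,
\[
e^{-(1+3\eta)\beta^2h(i\wedge\varsigma)/2}\,\Tr F\big(A_{(i\wedge\varsigma)h}\big),\qquad i=0,\dots,k_0,
\]
is a supermartingale, and it starts from $nF(1)$. Recall that $\beta^2hk_0=\beta$. With \eqref{eq:choice} we obtain
\[
\Pro(\varsigma\le k_0)\le n\,e^{(1+3\eta)\beta/2}\,\frac{F(1)}{F(M)}\le n\,e^{-(1-5\eta)\beta/2}\le n^{-\eps/2}.
\]
Adding $k_0n^{-100}$ for the times between the grid points gives the first assertion, with $2M$ in place of $M$.

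For the second assertion take $s_n=b_n$, so that $\rho=1$. Section \ref{sec:gauss} used only that $\|A_r\|$ stays bounded up to time $\lambda^2s^2/n$ with probability $1-o(1)$. Suppose this were true for the regular simplex up to time $(1+\eps)/(2\log n)$. The same argument would then give $L_n(\lambda)\to\lambda^2/2$ for all $\lambda<\sqrt{1+\eps}$. But we saw in Section \ref{sec:simplex} that $L_n(\lambda)\to\infty$ for $\lambda>1$.
\end{proof}

\end{document}
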